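\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\def\N{{\mathbb N}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\V{{\cal V}}
\def\J{{\cal J}}
\def\MR{{M_{\R}}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\MV}{MV}

\newtheorem*{theoremA*}{Theorem A}
\newtheorem*{theoremAs*}{Theorem A'}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The maximal number of lattice points of a lattice polytope with $k$ interior lattice points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $d\geq 4$ and every $k\geq 1$ the simplex of Zaks, Perles and Wills has more lattice points than any other $d$-dimensional lattice polytope with $k$ interior lattice points. The case $k=1$ is a conjecture of Nill from 2004. In toric geometry, this gives the sharp upper bound on the number of anticanonical sections of a Gorenstein toric Fano variety, and on the Picard number of a smooth toric weak Fano variety. The proof needs no computer classification.
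\end{abstract}

\section*{Introduction}

We describe the result for polytopes, then for toric varieties, and then explain what the proof takes from the geometry of numbers.

\smallskip

\textbf{Convex and discrete geometry:}
Zaks, Perles and Wills \cite{ZPW82} built from the Sylvester sequence a very large $d$-dimensional lattice simplex $S_{d,k}$ with $k$ interior lattice points. Nill \cite[Thm.~A]{Nil07} proved that for $d\geq4$ no other reflexive simplex reaches the volume of $S_{d,1}$. This was extended to simplices with one interior lattice point in \cite{AKN15} and to reflexive polytopes in \cite{BKN22}. The volume problem in dimension three was recently settled for all $k$ in \cite{LTTZ26}, which also refers to a sequel on simplices.

For $d\leq3$, Nill's theorem determines the largest number of lattice points as well. For $d\geq4$ he conjectured that $S_{d,1}$ is the unique maximizer of this number among \emph{all} lattice polytopes with one interior lattice point \cite[Conj.~1.7]{Nil07}. For simplices the question goes back to Hensley \cite{Hen83}, and it was left open in \cite{AKN15}. For four-dimensional reflexive polytopes it is answered by the classification \cite{KS00}. The version for arbitrary $k$ is the first case of the conjecture that $S_{d,k}$ maximizes every $h^*$-coefficient, see \cite{BK16} and \cite[Conj.~1.2]{CCJP26}. The estimates in \cite{Nil07,AKN15} pass from the volume to lattice points by Blichfeldt's inequality, and this loses a factor that is superexponential in $d$.

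Here we prove the sharp bound, with its equality case, for all lattice polytopes, all $d\geq4$ and all $k\geq1$ (Thm.~A). Dimension three and the higher $h^*$-coefficients are not treated.

\smallskip

\textbf{Algebraic and toric geometry:}
For an ample line bundle $L$ on a toric variety $X$, the result bounds $h^0(L)$ in terms of $h^0(K_X+L)$, provided the latter is positive (Thm.~A'). It also determines the largest Picard number of a smooth toric weak Fano variety. In \cite{CJR08} this number was read off from the classifications for $d\leq4$.

\smallskip

\textbf{Geometry of numbers:}
We reconstruct a polytope from its lattice projections, one dimension at a time. As long as the new fiber is short, the values of non-negative affine functions at the lattice points remain majorized by those on a Sylvester simplex (Prop.~\ref{step}). This comparison has no error term, and it is the main new ingredient. If no short fiber is available, we show that the polytope has too few lattice points.

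For this second part we bound the covering radius by volumes of projections (Thm.~\ref{cover}). Bounds of this kind, and the use of Laurent polynomials in proving them, appear in the recent preprints \cite{Flat26,IP26}. We do not claim this method as ours. A full proof is included because we depend on the exact constants.

\smallskip

\textbf{Organization of the paper:}
Sections 1 and 2 state the results. Section 3 relates a polytope to its projections and their fibers. Section 4 deals with the covering radius and Section 5 with the majorization. Theorem A is proved in Section 6.

\smallskip

\textbf{Remark:} Algebraic geometry enters the proof of Theorem A only through Theorem~\ref{cover}. We refer to \cite{Laz04} for multiplier ideals and to \cite{Sch14} for mixed volumes.

\section{The main result, convex-geometric}

Let $M$ be a lattice. For an $r$-dimensional convex body $K\subseteq\MR$ we write $G(K):=|K\cap M|$ and $\Vol(K):=r!\vol(K)$, where $\vol$ gives a fundamental cell volume one. Unimodular equivalence is denoted by $\cong$. We put $\N=\{0,1,2,\ldots\}$ and $s_+=\max(s,0)$.

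\begin{definition}
The \emph{Sylvester sequence} is given by $y_n=t_n+1$, where $t_0=1$ and $t_{n+1}=t_n(t_n+1)$. Thus $(t_n)=(1,2,6,42,1806,\ldots)$. We set
\[S_{d,k}:=\conv\bigl(0,\;y_0e_0,\ldots,y_{d-2}e_{d-2},\;(k+1)t_{d-1}e_{d-1}\bigr).\]
On $\R^j$ consider the integral affine function $h_j(x):=t_j(1-\sum_{i<j}x_i/y_i)$, and put
\[\sigma_j:=\sum_{m\in\N^j}h_j(m)_+,\qquad n_j:=|\{m\in\N^j:h_j(m)\geq0\}|.\]
\end{definition}

We have $h_0=1$ and
\begin{equation}\label{rec}
h_{j+1}(x,x_j)=(t_j+1)h_j(x)-t_jx_j.
\end{equation}
The non-negative values of $h_2$ on $\N^2$ are $6,4,3,2,1,0,0$. Those of $h_3$ are
\begin{equation}\label{list}
42,36,30,28,24,22,21,18,16,15,14,12,10,9,8,7,6,4,3,2,1,0,0,0.
\end{equation}
So $\sigma_3=328$ and $n_3=24$. By (\ref{rec}), $\sigma_4$ is the sum of $22h(h+1)$ over this list, that is, $\sigma_4=177716$; moreover $n_4=353$. Counting along $e_{d-1}$ gives $G(S_{d,k})=(k+1)\sigma_{d-1}+n_{d-1}$.

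\begin{theoremA*}
Let $d\geq4$ and $k\geq1$. Every $d$-dimensional lattice polytope $P$ with exactly $k$ interior lattice points satisfies
\[G(P)\leq(k+1)\sigma_{d-1}+n_{d-1},\]
with equality iff $P\cong S_{d,k}$.
\end{theoremA*}

\begin{corollary}[Nill's conjecture]
For $d\geq4$, the reflexive simplex $S_{d,1}$ is the only $d$-dimensional lattice polytope with one interior lattice point that has the maximal number of lattice points.
\end{corollary}

This number is $680$ for $d=4$ and $355785$ for $d=5$.

\smallskip

We will use two known theorems. The first is the sum of the inequalities $h^*_i\geq h^*_1$, $1\leq i\leq r-1$, of \cite{Hib94}. The second is contained in \cite[Thm.~2.8]{AKN15}.

\begin{theorem}[Hibi]\label{hibi}
An $r$-dimensional lattice polytope $Q$ with $n\geq1$ interior lattice points satisfies $\Vol(Q)\geq1+(r-1)(G(Q)-r-1)+n$.
\end{theorem}

\begin{theorem}[Averkov, Kr\"umpelmann, Nill]\label{akn}
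If a $d$-dimensional lattice polytope with $k\geq1$ interior lattice points contains $(k+1)t_{d-1}+1$ collinear lattice points, then it is equivalent to $S_{d,k}$.
\end{theorem}

\section{The main result, algebro-geometric}

Let $P$ be the polytope of an ample line bundle $L$ on a toric variety $X$. Then $h^0(L)$ counts the lattice points of $P$, and $h^0(K_X+L)$ counts the interior ones. So Theorem A reads as follows.

\begin{theoremAs*}
Let $L$ be an ample line bundle on a projective toric variety $X$ of dimension $d\geq4$, with $k:=h^0(K_X+L)\geq1$. Then
\[h^0(L)\leq(k+1)\sigma_{d-1}+n_{d-1}.\]
Equality holds iff $X\cong\P(n/y_0,\ldots,n/y_{d-2},1,1)$ and $L\cong{\cal O}(n)$, where $n=(k+1)t_{d-1}$. In particular, $h^0(-K_X)\leq2\sigma_{d-1}+n_{d-1}$ if $X$ is a Gorenstein toric Fano variety.
\end{theoremAs*}

\begin{corollary}
The largest Picard number of a smooth projective toric variety of dimension $d\geq4$ with $-K_X$ nef is $2\sigma_{d-1}+n_{d-1}-d-1$.
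\end{corollary}

Indeed, the Picard number is the number of rays minus $d$, and the ray generators are non-zero lattice points of a reflexive polytope. Conversely, $S_{d,1}$ has a regular unimodular triangulation \cite{CCJP26}, and the fan over its boundary attains the bound.

\section{Quotients and fibers}

\begin{definition}
Let $K\subseteq\MR$ be a convex body of dimension $r$.
\begin{itemize}
\item A \emph{quotient} of $K$ is its image under a surjective lattice homomorphism $\pi:M\to\Z^j$. We put $K_q:=K\cap\pi^{-1}(q)$ and call $K_0$ \emph{the fiber}. Volumes of fibers refer to the lattice $\ker\pi$.
\item $W_j(K)$ is the infimum of $\Vol$ over the $j$-dimensional quotients. So $W_0=1$, $W_1$ is the lattice width, and $W_r=\Vol(K)$. For rational polytopes the infimum is attained.
\item If $0$ is an interior point, a \emph{height} on $K$ is an affine function $\ell$ with $\ell\geq0$ on $K$ and $\ell(0)=1$.
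\item The \emph{order} of a rational point $x$ is the least $n\geq1$ with $nx\in M$.
\end{itemize}
\end{definition}

A non-negative concave function $\phi$ on $K$ satisfies $\phi\leq\phi(0)\ell$ for some height $\ell$. On a polytope, each height is a convex combination of the heights $\ell_E$ that vanish on the facets $E$.

Let $K'$ be the quotient along a primitive vector $e$, and let $D$ be the largest lattice length of a chord of $K$ parallel to $e$. Since the chord length is concave on $K'$,
\begin{equation}\label{chord}
D\Vol(K')\leq\Vol(K)\leq rD\Vol(K').
\end{equation}

Mixed volumes are normalized by $\MV(Q,\ldots,Q)=\Vol(Q)$. For a polytope $Q$ with $0$ in its interior and a non-empty compact convex set $C\subseteq Q$, the facet formula for mixed volumes says
\begin{equation}\label{mixed}
\Vol(Q)-\MV(C,Q,\ldots,Q)=\sum_E\Vol(\conv(0,E))\,\min_C\ell_E.
\end{equation}

\begin{lemma}\label{fiber}
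Let $Q$ be an $r$-dimensional polytope with $0$ in its interior and with vertices of order at most $u$.
\begin{enumerate}
\item Put $H=u^r\Vol(Q)$. For each facet $E$ and all $s\geq0$,
\[\Vol\{x\in Q:\ell_E(x)\geq s\}\leq\Vol(Q)\,(1-s/H)_+^r.\]
\item Let $Q'$ be a $j$-dimensional quotient with fiber $F$, and put $u'=u^{j+1}\Vol(Q')$. Then the vertices of $F$ have order at most $u'$, and
\[u^{r+1}\Vol(Q)\leq(u')^{r-j+1}\Vol(F).\]
\end{enumerate}
\end{lemma}

\begin{proof}
1. We have $\Vol(\conv(0,E))\geq u^{-r}$. Apply (\ref{mixed}) to the set $C$ on the left, and use Minkowski's inequality $\MV(C,Q,\ldots,Q)^r\geq\Vol(C)\Vol(Q)^{r-1}$.

2. We may assume $0<j<r$. A vertex $x$ of $F$ lies in a face of $Q$ on which $\pi$ is injective. Hence $x\in\conv(x_0,\ldots,x_j)$ for vertices $x_i$ of $Q$ with affinely independent images. Let $o_i$ be the order of $x_i$. The integer vectors $(o_i\pi(x_i),o_i)$ have a determinant of absolute value $n\leq u'$. By Cramer's rule, $nx$ is an integer combination of the $o_ix_i$.

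Put $s=r-j$. By the Brunn--Minkowski inequality, $\Vol(Q_q)\leq\ell(q)^s\Vol(F)$ for a height $\ell$ on $Q'$. By 1.\ and convexity, the mean of $\ell^s$ on $Q'$ is at most $(u^j\Vol(Q'))^s/\binom rs$. Integrating gives $\Vol(Q)\leq\Vol(Q')(u^j\Vol(Q'))^s\Vol(F)$, which is the claim.
\end{proof}

\section{Covering radius and volume}

The \emph{covering radius} $\mu(K)$ is the least $\mu$ with $\mu K+M=\MR$. Recall that $\mu(K)<1$ iff every translate of $K$ has an interior lattice point.

\begin{theorem}\label{cover}
Let $K$ be an $r$-dimensional convex body, and let $a_1,\ldots,a_r>0$ satisfy $W_j(K)\geq a_1\cdots a_j$ for $1\leq j\leq r$. Then
\[\mu(K)\leq\frac1{a_1}+\cdots+\frac1{a_r}.\]
\end{theorem}

The inequality is strict if $\Vol(K)>a_1\cdots a_r$, since then $a_r$ can be increased.

The proof cuts down log canonical centers as in \cite{AS95}. It uses the basis type divisors of \cite{FO18}, adapted to two filtrations as in \cite{AZ22}. Let $T={\rm Spec}\,\C[M]$. Let $\V$ be the set of positive rational multiples of divisorial valuations over $T$ whose center contains the identity $1$. We write $A(v)$ for the log discrepancy. The following lemma is a variant of an inequality of Xu and Zhuang \cite{XZ21}, and we follow their argument.

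\begin{lemma}\label{sum}
Let $v,v'\in\V$, and let $\Gamma\subseteq\C[M]\setminus\{0\}$ be finite. There is $v''\in\V$ with $A(v'')\leq A(v)+A(v')$ and $v''(g)\geq v(g)+v'(g)$ for all $g\in\Gamma$.
\end{lemma}

\begin{proof}
We may assume that $\Gamma\neq\emptyset$ and that all $e_g:=v(g)+v'(g)$ are positive. Choose $m>0$ such that all $m/e_g$ are integers. Let $\mathfrak c$ be the ideal generated by the $g^{m/e_g}$, and put $s=(A(v)+A(v'))/m$. The summation formula \cite{Tak06,JM08} states that $\J(\mathfrak c^s)$ is the sum of the ideals $\J(\Delta)$, where $\Delta=\sum_gs_g\,{\rm div}(g^{m/e_g})$ with $s_g\geq0$ and $\sum s_g=s$.

Each such $\Delta$ has $v(\Delta)+v'(\Delta)=A(v)+A(v')$, so it is not klt at $1$. Hence $\J(\mathfrak c^s)$ vanishes at $1$, and some $v''\in\V$ has $A(v'')\leq s\,v''(\mathfrak c)$. Scale it so that $v''(\mathfrak c)=m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
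After dilating, translating and approximating from inside, it suffices to prove the following. Let $K$ be a rational polytope, and let $\xi_i>0$ be rational numbers with $\sum\xi_i<1$ and $W_j(K)\,\xi_1\cdots\xi_j>1$ for $1\leq j\leq r$. Then $K$ contains a lattice point.

\smallskip

\textbf{Part I: Spaces of Laurent polynomials.}
Let $K^0$ be a rational translate of $K$ with $0$ in its interior, and let $\|\cdot\|$ be its gauge function. For a Laurent polynomial $f$, let $\|f\|$ be the largest gauge of an exponent.

A subtorus $Z\subseteq T$ of dimension $j\geq1$ corresponds to a surjection $\pi:M\to\Z^j$. Choose $C_Z$ such that the ideal $I_Z$ has generators with $\|f\|\leq C_Z$. Lift the lattice points of $n\pi(K^0)$ to a set $\Omega_Z\subseteq M$, increasing their gauges by an amount bounded independently of $n$. As $n\to\infty$, we have $|\Omega_Z|\sim\Vol(\pi K)n^j/j!$, and the mean gauge on $\Omega_Z$ is asymptotic to $\frac j{j+1}n$.

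Give a variable $z_i$ the weight $\xi_i$. Let $\omega_Z$ be the least total weight of $|\Omega_Z|$ distinct monomials in $z_1,\ldots,z_j$. Then
\[\omega_Z/|\Omega_Z|\sim\tfrac j{j+1}\,n\,(\Vol(\pi K)\xi_1\cdots\xi_j)^{1/j}.\]
So we can fix $n$, depending on $Z$, such that $|\Omega_Z|\geq2$ and
\begin{equation}\label{cost}
\sum_{m\in\Omega_Z}(\|m\|+C_Z)\leq\omega_Z.
\end{equation}

Let $E_Z$ be the span of the characters in $\Omega_Z$. It restricts injectively to $Z$. A basis of $E_Z$ defines the ideal $\mathfrak a=\prod_f((f)+I_Z)$, where $f$ runs through the basis. For $v\in\V$ let $S_Z(v)$ be the maximum of $v(\mathfrak a)$ over all bases. It is attained by each basis adapted to the filtration $f\mapsto\min(v(f),v(I_Z))$.

Two filtrations have a common adapted basis. By putting such bases and generators of ideals into $\Gamma$, we may therefore require two more properties in Lemma~\ref{sum}: the center of $v''$ lies in the centers of $v$ and $v'$, and $S_Z(v'')\geq S_Z(v)+S_Z(v')$ for finitely many given $Z$.

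\smallskip

\textbf{Part II: A flag of subtori.}
We construct subtori $T=Z_0\supsetneq\cdots\supsetneq Z_p=\{1\}$ and rational numbers $c_0,\ldots,c_{p-1}\geq0$ such that, for $1\leq l\leq p$,
\[\Theta_l:=\sum_{i<l}c_iS_{Z_i}\leq A\quad\text{on }\V,\]
with equality at some $v_l$ with center $Z_l$. We start with $\Theta_0=0$.

Suppose $Z_l\neq\{1\}$ has been found. Choose bases of $E_{Z_0},\ldots,E_{Z_l}$, with ideals $\mathfrak a_0,\ldots,\mathfrak a_l$. Consider the largest $c\geq0$ for which $\mathfrak a_l^c\prod_{i<l}\mathfrak a_i^{c_i}$ is log canonical at $1$. The bases vary in an algebraic family, which has a finite stratification with simultaneous log resolutions. So $c$ takes only finitely many values. Let $c_l$ be the least one; it is finite because $\dim E_{Z_l}\geq2$.

Then $\Theta_{l+1}\leq A$. Equality holds at some $v$ with $v(\mathfrak a_l)>0$, and the center of this $v$ is a proper subvariety of $Z_l$. By Lemma~\ref{sum}, among the centers of the valuations with equality there is one, $Y$, that lies in all the others. Translation by $y\in Y$ preserves $E_{Z_i}$ and $I_{Z_i}$ for $i\leq l$. Hence $y^{-1}Y$ is such a center too, and $y^{-1}Y=Y$. So $Z_{l+1}:=Y$ is a subtorus.

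\smallskip

\textbf{Part III: We show $\sum_lc_l\,\omega_{Z_l}<1$.}
Choose a basis $\chi_1,\ldots,\chi_r$ of characters such that each $Z_l$ is defined by the functions $z_i:=\chi_i-1$ with $i>\dim Z_l$. Let $v_\xi$ be the monomial valuation with $v_\xi(z_i)=\xi_i$. Then $A(v_\xi)=\sum\xi_i<1$.

For $f\in E_{Z_l}$, let $\bar f$ be obtained by setting $\chi_i=1$ for $i>\dim Z_l$. Choose a basis of $E_{Z_l}$ for which the $\bar f$ have distinct lowest monomials in the $z_i$, for an order refining the weight. The product $g_l$ of these $\bar f$ has $v_\xi(g_l)\geq\omega_{Z_l}$. So it suffices to prove the case $l=0$ of
\begin{equation}\label{desc}
\Theta_l(v)+\sum_{i\geq l}c_i\,v(g_i)\leq A(v)\qquad(v\in\V).
\end{equation}

This holds for $l=p$. Assume it for $l+1$. If $l=0$, use $v(g_0)\leq S_T(v)$. If $l\geq1$, apply Lemma~\ref{sum} to $Nv_l$ and $v$, with all the $\bar f$ in $\Gamma$. For large $N$ and each $f$ in the chosen basis of $E_{Z_l}$, we get $v''(I_{Z_l})\geq Nv_l(I_{Z_l})\geq v(\bar f)$. Since $(f)+I_{Z_l}=(\bar f)+I_{Z_l}$, this gives $S_{Z_l}(v'')\geq v(g_l)$. Therefore
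\[NA(v_l)+A(v)\geq A(v'')\geq N\Theta_l(v_l)+\Theta_l(v)+\sum_{i\geq l}c_i\,v(g_i).\]
The terms with $N$ cancel, and (\ref{desc}) follows.

\smallskip

\textbf{Part IV: The lattice point.}
Take bases of the $E_{Z_l}$ adapted both to the filtration of $v_p$ and to $\|\cdot\|$. Then $\prod\mathfrak a_l^{c_l}$ is log canonical at $1$, and $\sum c_lv_p(\mathfrak a_l)=A(v_p)$. Let $\mathfrak m$ be the ideal of $1$. For small rational $\epsilon>0$, the point $1$ is isolated in the non-klt locus of
\[\mathfrak m^{\epsilon A(v_p)/v_p(\mathfrak m)}\prod_l\mathfrak a_l^{(1-\epsilon)c_l}.\]
Replace $\mathfrak m$ and each factor $(f)+I_{Z_l}$ by the average of the divisors of many general linear combinations of its generators. We obtain a principal $\Q$-divisor $\Delta=\sum\gamma_i\,{\rm div}(f_i)$, $\gamma_i>0$, with the same multiplier ideal on $T$. By (\ref{cost}) and Part III, $\gamma:=\sum\gamma_i\|f_i\|<1$ when $\epsilon$ is small.

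Let $X$ be a smooth projective toric variety whose fan refines the normal fan of $K$. Let $D\sim_\Q D^0$ be the toric $\Q$-divisors of $K$ and $K^0$. On $X$, the divisor $\Delta'=\Delta+\gamma D^0+\lceil D\rceil-D$ is effective, and $\lceil D\rceil-\Delta'\sim_\Q(1-\gamma)D$ is nef and big. Nadel's theorem gives $H^1({\cal O}(K_X+\lceil D\rceil)\otimes\J(\Delta'))=0$. The zero scheme of $\J(\Delta')$ has an isolated point, so $H^0(K_X+\lceil D\rceil)\neq0$. This space is spanned by the interior lattice points of $K$.
\end{proof}

We pass to bodies with interior lattice points by pigeonhole arguments. For the second one compare \cite[Prop.~1.6]{FL22}.

\begin{lemma}\label{pigeon}
Let $K$ be an $r$-dimensional convex body with at most $k$ interior lattice points, and put $\lambda=1-\mu(K)$.
\begin{enumerate}
\item With respect to a sublattice of index greater than $k$, the covering radius of $K$ is at least $1$.
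\item Let $\lambda>0$. Every chord of $K$ in a lattice direction has lattice length at most $k/\lambda$. If $K'$ is a $j$-dimensional quotient and $m,n$ are positive integers with $m>n/\lambda$, then $G(nK)\leq k\,m^{r-j}\,G(nK')$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Some coset of the sublattice misses the interior of $K$.

2. Let $0<s<\lambda$. Since $K=sK+(1-s)K$ and $1-s>\mu(K)$, each translate of $sK$ is moved into the interior of $K$ by a lattice vector. So it contains at most $k$ lattice points. This bounds the chords. For $s=n/m$ it shows that $nK$ has at most $k$ points in each class modulo $mM$. Each fiber meets at most $m^{r-j}$ classes.
\end{proof}

\begin{lemma}\label{sublattice}
Let $K$ have a chord of lattice length $D$ parallel to a primitive vector $e$. Let $M'\subseteq M$ be a sublattice of index $p$ with $M'+\Z e=M$, and let $K'=\pi(K)$ be a $j$-dimensional quotient. If $\pi(e)=0$, passing to $M'$ does not change $\Vol(K')$. Otherwise $\Vol(K')\geq D\,W_{j-1}(K)$, and passing to $M'$ divides it by at most $p$.
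\end{lemma}

\begin{proof}
The index of $\pi(M')$ in $\pi(M)$ is at most $p$, and it is $1$ if $\pi(e)=0$. If $\pi(e)\neq0$, apply (\ref{chord}) to $K'$.
\end{proof}

Call $(a_1,\ldots,a_r)$ \emph{steep} if $\sum1/a_i\leq1$, if $a_r\geq2ra_{r-1}$ (when $r\geq2$), and if
\[2a_{j+1}\cdots a_r\geq\frac{r!}{j!}(3a_j)^{r-j}\qquad(1\leq j<r).\]

\begin{proposition}\label{steep}
Let $(a_1,\ldots,a_r)$ be steep, and put $\tau_j=a_1\cdots a_j$. Let $K$ be an $r$-dimensional convex body with at most $k$ interior lattice points, $k\geq1$, and with $W_j(K)\geq\tau_j$ for $j<r$. Then $\Vol(K)\leq\frac43(k+1)\tau_r$.
\end{proposition}

\begin{proof}
One of the even numbers $m=2^a3^b$, that is, of $2,4,6,8,12,16,18,24,\ldots$, lies in $[k+1,\frac43(k+1)]$. Assume $\Vol(K)>m\tau_r$. We find a sublattice of index $m$ for which still $W_j\geq\tau_j$ for $j<r$. By Theorem~\ref{cover}, this contradicts Lemma~\ref{pigeon}(1).

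Put $p=3$ if $3\mid m$, and $p=2$ otherwise. It suffices to find a sublattice of index $p$ with this property, and to repeat the argument with $m/p$. Apply Lemma~\ref{sublattice} to a chord whose lattice length $D$ is maximal among all directions. We have to show $\Vol(K')\geq p\tau_j$ whenever $\pi(e)\neq0$.

This is clear if $D\geq pa_j$. Otherwise all fibers of $\pi$ have $\vol\leq D^{r-j}\leq(pa_j)^{r-j}$ by Blichfeldt's principle. Hence
\[\Vol(K')\geq m\tau_j\cdot\frac{j!\,a_{j+1}\cdots a_r}{r!\,(pa_j)^{r-j}}.\]
For $p=3$ the fraction is at least $1/2$, and $m\geq6$. For $p=2$ it is at least $1$.
\end{proof}

We apply this to the following sequences $(U_0,U_1,\ldots)$. The table gives the terms up to an index $r_0$, and from there on $U_{i+1}=U_i(U_i+1)$.
\[\begin{array}{c|l|c|l}
&(U_0,\ldots,U_{r_0})&r_0&\text{range}\\\hline
{\rm(a)}&(u)&0&u\geq700,\ r\geq1\\
{\rm(b)}&(u,\ U_1,\ U_1(U_1/2+1)),\ U_1=u(u+2)&2&u\geq42,\ r\geq2\\
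{\rm(c)}&(6,\,48,\,1200)&2&r\geq3\\
{\rm(d)}&(2,\,8,\,38,\,988)&3&r\geq4\\
{\rm(e)}&(1,\,5/2,\,7,\,37,\,709)&4&r\geq5
\end{array}\]
Write $u=U_0$ and $a_i=U_i/(uU_{i-1})$, so that $\tau_i=U_i/u^{i+1}$.

In the stated ranges $(a_1,\ldots,a_r)$ is steep. First, $\sum_{i>r_0}1/a_i=u/U_{r_0}$ by telescoping, and in each row $\sum_{i\leq r_0}1/a_i+u/U_{r_0}\leq1$. The other two conditions are checked directly for the shortest vectors in (c), (d), (e), namely
\[(\tfrac43,\tfrac{25}6,\tfrac{1201}6),\qquad(2,\tfrac{19}8,13,\tfrac{989}2),\qquad(\tfrac52,\tfrac{14}5,\tfrac{37}7,\tfrac{709}{37},710).\]
These conditions persist when an increasing vector is extended by a term $a_{i+1}\geq3(i+1)a_i$. That inequality holds for all later terms, and for all terms in (a) and (b).

\begin{proposition}\label{volume}
Take one of these sequences and $r$ in its range. Let $F$ be an $r$-dimensional polytope with $0$ in its interior, with at most $k$ interior lattice points and with vertices of order at most $u$. Assume $W_i(F)\geq U_i/u^{i+1}$ for $1\leq i<r_0$, and put $\nu=\max(1,\mu(F))$. Then
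\[u^{r+1}\nu^r\Vol(F)\leq\tfrac43(k+1)U_r.\]
\end{proposition}

\begin{proof}
We use induction on $r$. Some translate of $\nu F$ has at most $k$ interior lattice points. If Proposition~\ref{steep} applies to it, we are done.

Otherwise $F$ has a quotient $F'$ of dimension $i$, where $\max(1,r_0)\leq i<r$, with $u':=u^{i+1}\Vol(F')<\nu^{-i}U_i$. By Lemma~\ref{fiber}(2), the vertices of its fiber $F''$ have order at most $U_i$. As $U_i\geq700$, the induction hypothesis for (a) gives $U_i^{r-i+1}\Vol(F'')\leq\frac43(k+1)U_r$. Now use the inequality in Lemma~\ref{fiber}(2) and $i(r-i+1)\geq r$.
\end{proof}

\section{Tame polytopes}

A \emph{test function} is a convex non-decreasing function $g:\R\to\R$ that vanishes near $-\infty$.

\begin{definition}
Let $B\subseteq\R^j$ be a lattice polytope with $0$ in its interior, and put $\kappa:=\max(1,\Vol(B)/t_j)$. We call $B$ \emph{tame} if $\kappa\leq8/7$ and the following hold for every height $\ell$ and every test function $g$:
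\begin{itemize}
\item[(T1)] $\sum_{q\in B\cap\Z^j}g(\kappa\ell(q))\leq\sum_{m\in\N^j}g(h_j(m))$.
\item[(T2)] $\int_Bg(\kappa\ell)\leq\int_{\R^j_{\geq0}}g(h_j)$.
\item[(T3)] If $j\geq2$ and $\sum_{q\in B\cap\Z^j}\ell(q)=\sigma_j$, then $\max_B\ell\geq t_j$.
\end{itemize}
\end{definition}

A point is tame. If $B$ is tame and $j\leq2$, then $\kappa=1$, because $\Vol(B)$ is an integer.

\begin{proposition}\label{step}
Let $B'\subseteq\R^{j+1}$ be a lattice polytope with $0$ in its interior. Suppose it has a tame $j$-dimensional quotient $B$ whose fiber has length $L<1+2/(\kappa t_j)$. Then $B'$ is tame.
\end{proposition}

\begin{proof}
Write $t=t_j$ and $u=\kappa t$, and let $\kappa'$ be the constant of $B'$. Use lattice coordinates $(q,x)$ in which the fiber is $[-\alpha,\beta]$ with $\beta\leq\alpha$. By Lemma~\ref{fiber}(2), $\alpha$ and $\beta$ have denominators at most $u$. The assumption on $L$ therefore forces
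\[1/u\leq\beta\leq\alpha\leq1.\]

The length of $B'_q$ is at most $L$ times a height on $B$. So (T2) for $g(s)=s_+$ gives $\Vol(B')\leq Lt^2$. If $\kappa'>1$, it follows that $L>1+1/t$ and $\kappa'\leq Lt/(t+1)$. This cannot happen for $t\leq2$, where $L\in\frac1t\Z$. Thus $\kappa'>1$ implies $t\geq6$ and $\kappa'\leq(t+2)/(t+1)\leq8/7$.

Let $\ell$ be a height on $B'$, with $\ell(0,x)=1-cx$. Then $|c|\leq1/\beta$. Put $C=u$ if $\kappa'=1$, and $C=t$ otherwise. In both cases $\kappa'|c|\leq C$; in the second this follows from $L/\beta\leq L/(L-1)\leq t+1$. Define
\[\phi(q):=\tfrac12\max_{B'_q}(\kappa'\ell+Cx)+\tfrac12\max_{B'_q}(\kappa'\ell-Cx).\]
This function is concave and non-negative on $B$, and
\begin{equation}\label{phi}
\phi(0)=\kappa'\Bigl(1+c\,\frac{\alpha-\beta}2\Bigr)+\frac{CL}2\leq\frac L2\Bigl(\frac{\kappa'}\beta+C\Bigr).
\end{equation}

\emph{Claim:} $\phi(0)\leq\kappa(t+1)$.

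If $\kappa'=1$, then $1/u\leq\beta\leq1$ gives
\begin{equation}\label{phi1}
\phi(0)\leq\tfrac12(1+\beta)(1/\beta+u)\leq1+u\leq\kappa(t+1).
\end{equation}
If $\kappa'>1$, then $\phi(0)\leq\frac{tL^2}{2(t+1)(L-1)}+\frac{tL}2$. This bound is convex in $L$. It equals $t+1$ at $L=1+1/t$, and it is smaller at $L=1+2/t$ because $t\geq6$. The claim follows.

So $\phi\leq(t+1)\kappa\ell'$ for a height $\ell'$ on $B$.

\smallskip

On the lattice points of $B'_q$, the values of $\kappa'\ell$ form an arithmetic progression with difference at most $C$. Stretch it about its mean until the difference is $C$. This does not decrease the sum of the values of a convex function $g$, and the largest term is now at most $\phi(q)$. As $C\geq t$, we get
\begin{equation}\label{chain}
\sum_{B'\cap\Z^{j+1}}g(\kappa'\ell)\leq\sum_{m\geq0}\sum_qg(\phi(q)-tm)\leq\sum_{m\geq0}\sum_qg\bigl((t+1)\kappa\ell'(q)-tm\bigr),
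\end{equation}
where $q$ runs through $B\cap\Z^j$. Apply (T1) for $B$ to each $m$. By (\ref{rec}), this gives (T1) for $B'$. The same argument, with intervals in place of progressions and integrals in place of sums, gives (T2).

For (T3), let $j\geq1$ and assume that the values of $\ell$ sum to $\sigma_{j+1}$. Then $\kappa'=1$, and for $g(s)=s_+$ we have equality in (\ref{chain}) and in each use of (T1). The term $m=0$ shows $\phi=(t+1)\kappa\ell'$ on $B\cap\Z^j$. So equality holds in (\ref{phi}) and (\ref{phi1}). Since $L<2$, this means $\kappa=\alpha=1$, $\beta=1/t$ and $c=t$. In particular $\phi(q)=\max_{B'_q}\ell$.

Put $z_q=(\ell'(q)-t+1)_+$. Then $\sum z_q\leq1$ by (T1), while equality for $m=t$ says $\sum((t+1)z_q-1)_+=t$. Hence some $z_q$ equals $1$. For this $q$ we get $\phi(q)=t(t+1)=t_{j+1}$.
\end{proof}

In dimension three we need one more source of tame polytopes.

\begin{proposition}\label{three}
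Let $B$ be a three-dimensional lattice polytope with $0$ in its interior. If $\Vol(B)\leq36$ and $W_2(B)\geq4$, then $B$ is tame.
\end{proposition}

\begin{proof}
Here $\kappa=1$. By convexity it suffices to prove (T1), (T2) and $\sum\ell<\sigma_3$ for $\ell=\ell_E$. Property (T2) follows from Lemma~\ref{fiber}(1), since $\Vol\{x\geq0:h_3(x)\geq s\}=42(1-s/42)_+^3$.

The function $h=\Vol(\conv(0,E))\,\ell_E\geq\ell_E$ is integral. Number the lattice points $q_1,q_2,\ldots$ of $B$ by decreasing value of $h$. Put $V=\Vol(B)$ and $C=\conv(q_1,\ldots,q_i)$. By (\ref{mixed}), $h(q_i)\leq V-\MV(C,B,B)$. The normalized volume of $C$ in its affine hull is at least $i-\dim C$. Therefore
\[\MV(C,B,B)\ \geq\ 4(i-1),\qquad\sqrt{2(i-2)V},\qquad\sqrt[3]{(i-3)V^2}\]
for $\dim C=1,2,3$, respectively. The first bound uses $W_2(B)\geq4$. The second uses $W_1(B)\geq2$ and the Alexandrov--Fenchel inequality. The third is Minkowski's inequality.

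Each resulting bound on $h(q_i)$ increases with $V$ where it is non-negative, so we may substitute $V=36$. For $i\geq4$ the third estimate is then the weakest. By Theorem~\ref{hibi}, $G(B)\leq21$, so at most $18$ values of $h$ are positive. They are bounded termwise by
\[36,32,28,25,22,20,18,17,16,15,14,13,12,11,11,10,9,9.\]
Each partial sum of this list is less than the corresponding partial sum of (\ref{list}). This weak majorization implies (T1). The total is $318<328$.
\end{proof}

\section{Proof of Theorem A}

We first record two estimates for the Sylvester simplices.

\begin{lemma}\label{moments}
Let $0\leq j<d$, $r=d-j$ and $s\geq0$. With sums over $m\in\N^j$,
\[\sum(h_j(m)+s)_+^r\leq\Bigl(1+\frac s{t_j}\Bigr)^d\sum h_j(m)_+^r,\qquad\sigma_{d-1}\geq\frac{t_{d-1}^2}{r!\,t_j^{r+1}}\sum h_j(m)_+^r.\]
\end{lemma}

\begin{proof}
Put $g(x)=x_+^r$, $|m|=\sum m_i/y_i$ and $\Phi(z)=\sum g(z-|m|)$. By convexity, $g'(z-|m|)/y_i\leq g(z-|m-e_i|)-g(z-|m|)$. Multiplying by $m_i$ and summing gives $\sum\frac{m_i}{y_i}g'(z-|m|)\leq\Phi(z)$. So $z\Phi'(z)\leq(r+j)\Phi(z)$, and $\Phi(z)/z^d$ is non-increasing. This is the first claim. For the second, bound the sum over the last $r-1$ coordinates in $\sigma_{d-1}$ from below by the integral.
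\end{proof}

Let $P$ be as in Theorem A, with $0$ one of its interior lattice points. Choose a tame quotient $B$ of $P$ whose dimension $j$ is maximal subject to $j\leq d-1$. Let $F$ be the fiber, and put $r=d-j$, $t=t_j$ and $u=\kappa t$. Then $F$ has at most $k$ interior lattice points, and its vertices have order at most $u$.

\medskip

\textbf{Part I: $j=d-1$.}
The segment $F$ has length at most $k+1$. So $P_q$ has length at most $(k+1)\ell(q)$ for a height $\ell$. By (T1) for $s_+$ and for $(s+1)_+$,
\[G(P)\leq k\sum_q\ell(q)+\sum_q(\ell(q)+1)\leq k\sigma_{d-1}+(\sigma_{d-1}+n_{d-1}).\]
In case of equality, (T3) gives a vertex $q$ of $B$ with $\ell(q)\geq t_{d-1}$, and $P_q$ contains $(k+1)\ell(q)+1$ lattice points. Theorem~\ref{akn} yields $P\cong S_{d,k}$.

\medskip

\emph{From now on let $j\leq d-2$. We show $G(P)<G(S_{d,k})$.}

\medskip

\textbf{Part II: Consequences of maximality.}
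Each quotient of $F$ is the fiber over $B$ of a quotient of $P$. So Proposition~\ref{step} gives
\[W_1(F)\geq1+2/u.\]

Let $j\leq1$. The only lattice polygon with an interior lattice point and $\Vol\leq3$ is $\conv((1,0),(0,1),(-1,-1))$. It is tame, by two applications of Proposition~\ref{step}. Hence $W_2(P)\geq4$, and Proposition~\ref{three} gives $W_3(P)\geq37$.

If $j=1$, then $2F$ is a lattice polytope, and $8W_2(F)\geq37$ by Lemma~\ref{fiber}(2). If $j=0$, we use that a planar convex body of lattice width $w$ has $\Vol\geq\frac34w^2$ \cite{FM74}. By integrality,
\begin{align*}
j=1:&\quad W_1(F)\geq2,\quad W_2(F)\geq19/4;\\
j=0:&\quad W_1(P)\geq3,\quad W_2(P)\geq7,\quad W_3(P)\geq37.
\end{align*}
So for $d\geq5$, Proposition~\ref{volume} applies to $F$. We use the sequence (b) if $j\geq3$, and (c), (d), (e) if $j=2,1,0$.

Put $\nu=\max(1,\mu(F))$. Since $\nu F$ contains a fundamental domain, $G(P_q)\leq\vol(P_q+\nu F)$. The function $(\vol(P_q+\nu F)/\vol(F))^{1/r}-\nu$ is concave and non-negative in $q$, with value $1$ at $0$. So it is bounded by a height $\ell$. Using $\ell+\nu\leq\nu(\ell+1)$ and (T1), we obtain
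\begin{equation}\label{count}
G(P)\leq\frac{\nu^r\Vol(F)}{r!\,\kappa^r}\sum_{m\in\N^j}(h_j(m)+\kappa)_+^r.
\end{equation}

\medskip

\textbf{Part III: $j\geq3$.}
By (\ref{count}), Proposition~\ref{volume} and Lemma~\ref{moments},
\[\frac{G(P)}{(k+1)\sigma_{d-1}}\leq\frac43\cdot\frac{U_r}{t_{d-1}^2}\cdot\kappa^{-2r-1}\Bigl(1+\frac\kappa t\Bigr)^d.\]
Since $t\geq42$ and $\kappa\leq8/7$,
\[\theta:=\frac{U_2+1}{t_{j+1}^2}\leq\kappa^4\Bigl(\frac{(t+2)^2}{2(t+1)^2}+\frac1{t^2}\Bigr)<0.525\,\kappa^4<0.9.\]
Moreover $U_r/t_{d-1}^2\leq\theta^{2^{r-2}}\leq\theta^{r-1}$ and $(1+\kappa/t)^d\leq1.15\cdot1.03^{r-2}$. So the ratio is at most $\frac43\cdot0.525\cdot1.15\cdot(0.9\cdot1.03)^{r-2}<1$.

\medskip

\textbf{Part IV: $j\leq2$ and $d\geq5$.}
We have $U_r\leq Y^{2^{d-4}}$ with $Y$ as in the table below. Combine Proposition~\ref{volume} with (\ref{count}) if $j=1,2$, and with Theorem~\ref{hibi} if $j=0$. This gives $G(P)\leq\frac43(k+1)\rho_dY^{2^{d-4}}+d+1$, where:
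\[\begin{array}{c|c|c|c|c}
j&Y&\rho_d&\frac43\rho_5Y^2&\frac43\rho_6(Y/1806)^4\\\hline
2&1201&(7^r+5^r+4^r+3^r+2^r+2)/(r!\,6^{r+1})&<141000&<0.0048\\
1&989&(3^r+2^r+1)/(r!\,2^{r+1})&<167000&<0.0044\\
0&710&1/(d-1)&<169000&<0.0064
\end{array}\]
As $n_{d-1}\geq d+1$, it suffices to show $\frac43\rho_dY^{2^{d-4}}<\sigma_{d-1}$. For $d=5$ this follows from $\sigma_4=177716$. For $d\geq6$, Lemma~\ref{moments} with $j=3$ reduces it to
\[\frac43\rho_d\Bigl(\frac Y{1806}\Bigr)^{2^{d-4}}<\frac{1+(6/7)^{d-3}}{42\,(d-3)!}.\]
For $d=6$ the right side exceeds $0.0064$. Passing from $d$ to $d+1$ multiplies it by at least $\frac6{7(d-2)}$. The left side is multiplied by at most $0.2^{2^{d-6}}$, which is smaller.

\medskip

\textbf{Part V: $j\leq2$ and $d=4$.}
Assume $G(P)\geq328(k+1)+24$. We derive a contradiction for each $j$.

\smallskip

\emph{Case $j=2$.} Consider a planar convex body with lattice width $w$ and $n$ interior lattice points. It has $\Vol\leq\frac{w^2}{w-1}(n+1)$ if $1<w\leq2$, and $\Vol\leq\frac92(n+1)$ if $w\geq2$. See \cite[Thms.~1.1, 1.2]{Boh23} for $n\geq1$ and \cite[Thm.~2.2]{AW12} for $n=0$; both are collected in \cite[Sect.~2]{LTTZ26}. Since $W_1(F)\geq4/3$, a suitable translate of $\nu F$ gives $\nu^2\Vol(F)\leq\frac{16}3(k+1)$. Now (\ref{count}) yields $G(P)\leq280(k+1)$.

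\smallskip

\emph{Case $j=1$.} Here $B=[-1,1]$. From $P_{-1}+P_1\subseteq2F$ we get
\[G(P)\leq G(2F)+G(F)+1.\]
Put $V=\Vol(F)$. The lattice points of $F$ are interior to $2F$, so Theorem~\ref{hibi} gives $2G(2F)+G(F)\leq8V+7$. Also $G(F)\leq\vol(F+\nu F)\leq\frac43\nu^3V$. Hence $G(P)\leq\frac{14}3\nu^3V+\frac92$, and so $\nu^3V>70(k+1)$.

The vector $a^*=(2,\frac{19}8,\frac{38}3)$ has reciprocal sum $1$ and product less than $70$. So Theorem~\ref{cover} gives $\mu(\nu F)<1$. Thus $\nu=1$ and $V>70(k+1)$.

Write $w=W_1(F)\in\frac12\Z$ and $v=W_2(F)\in\frac14\Z$. By (\ref{chord}), $F$ has a chord of lattice length at least $(k+1)x$, where $x=70/(3v)$. Lemma~\ref{sublattice} gives a sublattice of index $k+1$ for which
\[W_1\geq\min(w,x),\qquad W_2\geq\min(v,wx),\qquad W_3>70.\]
By Lemma~\ref{pigeon}(1) and Theorem~\ref{cover} for $a^*$, we must have $x<2$ or $wx<19/4$. So either $w=2$ and $v\geq10$, or $w\geq5/2$ and $v>35/3$.

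In these two cases apply Theorem~\ref{cover} to $F$ with $(2,5,7(k+1))$ and with $(\frac52,\frac{14}3,6(k+1))$, respectively. This bounds $\lambda=1-\mu(F)$ from below. Then apply Lemma~\ref{pigeon}(2), with a quotient of length $2$ in the first case and with a point in the second:
\[\begin{array}{c|c|c|l}
w&k&\lambda>&G(2F)+G(F)\leq\\\hline
2&1&2/9&5\cdot9^2+3\cdot5^2=480\\
2&2,\ldots,8&1/4&(5\cdot8^2+3\cdot4^2)k=368k\\
2&\geq9&2/7&(5\cdot7^2+3\cdot4^2)k=293k\\
\geq5/2&1,2&2/7&(7^3+4^3)k=407k\\
\geq5/2&\geq3&1/3&(6^3+3^3)k=243k
\end{array}\]
Each row contradicts the assumption.

\smallskip

\emph{Case $j=0$.} Theorem~\ref{hibi} gives $\Vol(P)>984(k+1)$. Write $b=W_2(P)$, $c=W_3(P)$ and $\lambda=1-\mu(P)$.

Let $c\leq46$. By (\ref{chord}), $P$ has a chord of lattice length greater than $\frac{37}7(k+1)$. Lemma~\ref{sublattice} gives a sublattice of index $k+1$ for which $W_1,\ldots,W_4$ are at least $3,7,37,984$. Theorem~\ref{cover} for $(\frac52,\frac{14}5,\frac{37}7,\frac{709}{37})$ now contradicts Lemma~\ref{pigeon}(1).

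Let $47\leq c\leq113$, and put $\lambda'=\frac{41}{168}-\frac7c$. Theorem~\ref{cover} for $(\frac83,\frac{21}8,\frac c7,\frac{984(k+1)}c)$ gives $\lambda\geq\lambda'-\frac c{984(k+1)}$. We have
\[c/984\leq\lambda'(1-\lambda')\qquad\text{and}\qquad c+6\leq656\lambda',\]
since both hold at the endpoints and the right sides are concave in $c$. The first inequality implies $k/\lambda+1\leq(k+1)/\lambda'$. By Lemma~\ref{pigeon}(2), this bounds the number of lattice points of $P$ on a line. A three-dimensional quotient of volume $c$ has at most $(c+6)/2$ lattice points, by Theorem~\ref{hibi}. So the second inequality gives $G(P)\leq328(k+1)$.

Let $c\geq114$. Take the largest $b_0\in\{7,8,9,13\}$ with $b_0\leq b$, and put $a_1=\min(3,\sqrt{b_0})$. Theorem~\ref{cover} for $(a_1,\frac{b_0}{a_1},\frac{114}{b_0},\frac{984(k+1)}{114})$ gives $\lambda>1/m$, with $m$ as in the table below.

Let $Q$ be a two-dimensional quotient of volume $b$, with $i\geq1$ interior lattice points. By Pick's formula, $G(Q)=b+2-i$. If $b=7$, then $i\geq3$: a lattice polygon with one or two interior lattice points has width $2$, unless it is three times the standard triangle \cite{CC12}. Apply Lemma~\ref{pigeon}(2) with the quotient $Q$, or with a point in the last row:
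\[\begin{array}{c|c|cc|cc}
&&\multicolumn{2}{c|}{k=1}&\multicolumn{2}{c}{k\geq2}\\
b&G(Q)\leq&m&G(P)\leq&m&G(P)\leq\\\hline
7&6&9&486&7&294k\\
8&9&7&441&6&324k\\
9,\ldots,12&13&6&468&5&325k\\
\geq13&&4&256&4&256k
\end{array}\]
Again each entry contradicts the assumption. This completes the proof of Theorem A.\qed

\end{document}
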